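\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\title[Exponential tails for rational maps]{Exponential tails and equilibrium measures for arbitrary rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\Crit{\mathrm{Crit}}
\newcommand\arr{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\cbar{{\overline{\mathbb{C}}}}
\newcommand\J{\mathcal{J}}
\newcommand\M{\mathcal{M}}
\newcommand\G{\mathcal{G}}
\newcommand\R{\mathcal{R}}
\newcommand\A{\mathcal{A}}
\newcommand\E{\mathcal{E}}
\newcommand\Hn{\mathcal{H}_n}
\newcommand\Pind{\mathcal{P}}
\newcommand\Lop{\mathcal{L}}
\newcommand\HD{\mathrm{HD}}
\newcommand\eps{\varepsilon}
\newcommand\rmk{\smallskip\noindent\emph{Remark: }}

\newtheorem{thm}{Theorem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Fact}[thm]{Fact}

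\begin{document}

\begin{abstract}
Potentials $-\phi-t\log|Df|$, with $\phi$ H\"older continuous and $t$ real, are studied for an arbitrary rational map $f$. When the pressure exceeds every invariant average of the potential, we construct a unique conformal measure and a unique equilibrium measure. The latter is generated by an induced Markov map with exponential tail, and the pressure is real analytic. We also characterise the non-exceptional conformal measures which admit such a Markov map. In particular, the geometric pressure function of every rational map has at most two phase transitions.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Let $f$ be a rational map of degree $d\geq2$ with Julia set $\J$. Extending work of Ledrappier \cite{L}, Dobbs \cite{D} determined when an ergodic invariant measure with positive Lyapunov exponent is absolutely continuous with respect to a conformal measure with Jacobian $e^\phi|Df|^t$. One of his equivalent conditions is that the measure be generated by an induced Markov map with integrable return time. His theorem takes both measures as given and provides no rate for the return time.

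In Theorem \ref{thm:main} we construct both measures, together with a Markov map with exponential tail, assuming only a pressure gap. Nothing is assumed about $f$. In Theorem \ref{thm:crit} we determine exactly when the integrable return time of \cite{D} can be improved to an exponential tail.

For $t=0$ the theory under a pressure gap is due to Denker and Urba\'nski \cite{DU} and Przytycki \cite{P90}; see \cite{IR} for the form of the gap and \cite{SUZ} for induced maps with exponential tail. For constant $\phi$ and $t<0$ it is due to Makarov and Smirnov \cite{MS}. For $t>0$ the potential is unbounded above at the critical points, and existence of an equilibrium measure no longer follows from semicontinuity. Dobbs expected one to exist, for $\phi=0$ and every rational map, whenever $t$ is below the first zero of the pressure.

The strongest result we know in this direction is that of Przytycki and Rivera-Letelier \cite{PR11}; see also the survey \cite{P18}. For constant $\phi$ they obtain existence, exponential tails and analyticity of the pressure under two hypotheses: $f$ has arbitrarily small nice (or pleasant) couples about its critical points, and $f$ is expanding away from the critical points. The second hypothesis fails in the presence of a parabolic or Cremer point, and the first is not known in general. They point out that analyticity was unknown for a general rational map even near $t=0$. We remove both hypotheses and allow any H\"older $\phi$. For recent work on parabolic maps without critical points in $\J$, see \cite{HT}.

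We induce on a small disc which has nothing to do with the critical points, using only inverse branches which contract at every step. These correspond to hyperbolic times \cite{ABV}. Inducing on a nested set at hyperbolic times is an idea of Pinheiro \cite{Pi}, used for H\"older potentials in \cite{PV}; it is related to the nice sets of \cite{R} and the regularly returning cylinders of \cite{D}.

The new part is the tail estimate, which has two halves. First, the preimages of a point which have few hyperbolic times grow in number at an arbitrarily small exponential rate (Proposition \ref{prop:count}). This adapts the count of bad pull-backs in \cite{PR07}, without nice sets. It plays the role of the uniform estimates for measures of large entropy in \cite{DT,BCS}; see also \cite{DL}. Second, first returns with many hyperbolic times have exponentially small total weight, since they can be cut in many ways into pieces of bounded total weight (Proposition \ref{prop:tail}). The passage from tails to analyticity follows \cite{SU,PR11}, and conformal measures were spread from induced maps in \cite{PR07,IT}.

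\subsection{Definitions and main results}
Distances $\sigma(\cdot,\cdot)$, balls and derivatives are spherical, and $\|Df\|:=\sup|Df|$. Fix $\alpha\in(0,1]$ and let $C^\alpha$ be the space of real $\alpha$-H\"older functions on $\cbar$. Given a pair $(\phi,t)\in C^\alpha\times\arr$, we always write
$$\psi:=\phi+t\log|Df|,\qquad S_n\psi:=\sum_{j=0}^{n-1}\psi\circ f^j .$$
Let $\M(f)$ be the set of ergodic invariant probability measures on $\J$. Each $\mu\in\M(f)$ has an entropy $h_\mu$ and an exponent $\chi_\mu=\int\log|Df|\,d\mu$. One has $\chi_\mu\geq0$ by \cite{P93} and $h_\mu\leq2\chi_\mu$ by Ruelle's inequality \cite{PU}. Let $\M^+(f)$ consist of those $\mu$ with $\chi_\mu>0$. The next two definitions are those of \cite{D}.

\begin{dfn}
A probability measure $m$ on $\J$ is \emph{$(\phi,t)$-conformal} if $m(f(A))=\int_Ae^\psi dm$ whenever $f$ is injective on the Borel set $A$. For $t<0$ this is required only for $A$ disjoint from the critical set $\Crit$, and $m(\Crit)=0$ is required too. It is \emph{non-exceptional} if every conformal measure obtained by restricting and normalising $m$, including $m$ itself, has support $\J$.
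\end{dfn}

\begin{dfn}\label{dfn:markov}
An \emph{expanding induced Markov map for $(f,m)$} is given by open topological discs $U,V$ with $\overline U\subset V$ and $m(U)>0$, sets $U_i\subset V_i\subset U$ and times $n_i$, such that:
\begin{itemize}
\item the $U_i$ are pairwise disjoint and cover $m$-almost all of $U$;
\item $f^{n_i}$ maps $V_i$ diffeomorphically onto $V$, with $|Df^{n_i}|>2$, and maps $U_i$ onto $U$;
\item for some $C,\delta>0$, $|Df^j|>Ce^{\delta j}$ on $f^{n_i-j}(U_i)$ for all $i$ and all $j\leq n_i$.
\end{itemize}
The map is $F:=f^{n_i}$ on $U_i$. It has \emph{integrable return time} if $\sum n_im(U_i)<\infty$. It then \emph{generates} the normalisation of $\sum_i\sum_{j<n_i}f^j_*(\nu_0|_{U_i})$, where $\nu_0$ is its absolutely continuous invariant probability measure. We say that $F$ has \emph{exponential tail} if $\sum e^{\theta n_i}m(U_i)<\infty$ for some $\theta>0$.
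\end{dfn}

\begin{thm}[Dobbs \cite{D}]\label{thm:dobbs}
For a non-exceptional $(\phi,t)$-conformal measure $m$ and $\mu\in\M^+(f)$, the following are equivalent:
\begin{enumerate}[(a)]
\item $\mu\ll m$;
\item $\mu$ has a density bounded away from zero on an open set of positive measure, which can be taken to be $\cbar$ if $t\geq0$;
\item $h_\mu=\int\psi\,d\mu$;
\item $\HD(\mu)=t+\chi_\mu^{-1}\int\phi\,d\mu$;
\item $\mu$ is generated by an expanding induced Markov map for $(f,m)$ with integrable return time.
\end{enumerate}
\end{thm}

Set
$$P(\phi,t):=\sup_{\mu\in\M(f)}\Big(h_\mu-\int\psi\,d\mu\Big),\qquad Q(\phi,t):=\sup_{\mu\in\M(f)}\Big(-\int\psi\,d\mu\Big).$$
Define $P^+$ and $Q^+$ in the same way with $\M^+(f)$ in place of $\M(f)$. All four functions are Lipschitz, since $0\leq\chi_\mu\leq\log\|Df\|$, and adding a constant $s$ to $\phi$ lowers each by $s$. An invariant probability measure on $\J$ with $h_\mu-\int\psi\,d\mu=P(\phi,t)$ is an \emph{equilibrium measure}. As in \cite{IR}, the pair $(\phi,t)$ is \emph{hyperbolic} if $Q(\phi,t)<P(\phi,t)$.

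\begin{thm}\label{thm:main}
Let $f$ be any rational map of degree at least two and let $(\phi,t)$ be hyperbolic. Then:
\begin{enumerate}[$1^\circ$.]
\item there is exactly one $(\phi+P(\phi,t),t)$-conformal measure $m$, and it is non-atomic and non-exceptional;
\item there is exactly one equilibrium measure $\mu$; it has positive entropy and satisfies (a)--(e) for the pair $(\phi+P(\phi,t),t)$;
\item $\mu$ is generated by an expanding induced Markov map for $(f,m)$ with exponential tail;
\item for $u$ H\"older and $v$ bounded and measurable, $\int u\cdot v\circ f^n\,d\mu-\int u\,d\mu\int v\,d\mu$ tends to zero exponentially fast, and $u$ satisfies the central limit theorem (possibly with zero variance);
\item $P$ is real analytic on a neighbourhood of $(\phi,t)$ in $C^\alpha\times\arr$.
\end{enumerate}
\end{thm}
\begin{proof}
Hyperbolic pairs form an open set. For such a pair, measures which nearly realise $P$ have positive entropy and so lie in $\M^+(f)$. Thus $Q^+\leq Q<P=P^+$, and Proposition \ref{prop:pressure} gives $5^\circ$.

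Add a constant to $\phi$ so that $P(\phi,t)=0$. Proposition \ref{prop:conformal} gives $1^\circ$. Proposition \ref{prop:mu} gives an equilibrium measure $\mu\in\M^+(f)$ satisfying $4^\circ$, and $h_\mu=\int\psi\,d\mu\geq-Q(\phi,t)>0$. Proposition \ref{prop:markov} gives $3^\circ$, so (a)--(e) hold.

If $\mu'$ is any equilibrium measure and $u\in C^\alpha$, then $P(\phi+su,t)\geq-s\int u\,d\mu'$ for all real $s$, with equality at $s=0$. By $5^\circ$ this determines $\int u\,d\mu'$, so $\mu'=\mu$.
\end{proof}

\begin{thm}\label{thm:crit}
Let $f$ be any rational map of degree at least two and $m$ a non-exceptional $(\phi,t)$-conformal measure. The following are equivalent:
\begin{enumerate}[$1^\circ$.]
\item $(f,m)$ admits an expanding induced Markov map with exponential tail;
\item some $\mu\in\M^+(f)$ satisfies (a)--(e), and $\inf_{\nu\in\M^+(f)}\int\psi\,d\nu>0$;
\item $Q^+(\phi,t)<P^+(\phi,t)=0$.
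\end{enumerate}
\end{thm}
\begin{proof}
Under $1^\circ$ the generated measure lies in $\M^+(f)$ and satisfies (e), so Proposition \ref{prop:converse} gives $2^\circ$. Under $2^\circ$ we have $Q^+<0$, and $P^+\geq0$ by (c), while $P^+\leq0$ by Lemma \ref{lem:nonpos}. That $3^\circ$ implies $1^\circ$ is contained in Proposition \ref{prop:markov}.
\end{proof}

\rmk For $\phi=0$ and $t$ the first zero of the pressure, this is close to the statistical characterisation of topological Collet--Eckmann maps in \cite{PR07}.

\subsection{The geometric pressure function}
Write $P(t):=P(0,t)$. By \cite[Proposition 2.1]{PR11}, the pair $(0,t)$ is hyperbolic exactly when $t$ lies in an interval $(t_-,t_+)$, where $-\infty\leq t_-<0<t_+\leq\infty$. Moreover $t_+$ is at least the first zero of $P$, and $P$ is linear on $(-\infty,t_-]$ and on $[t_+,\infty)$.

\begin{cor}
For every rational map of degree at least two, $P$ is real analytic on $(t_-,t_+)$, and hence at all but at most two points of $\arr$. For each $t\in(t_-,t_+)$ the potential $-t\log|Df|$ has a unique equilibrium measure, which is exponentially mixing. For $t\notin(t_-,t_+)$, no non-exceptional $(P(t),t)$-conformal measure admits an expanding induced Markov map with exponential tail.
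\end{cor}
\begin{proof}
The first two claims follow from Theorem \ref{thm:main}. The extreme values of $\chi_\mu$ are approached by repelling cycles \cite[Proposition 2.3]{PR11}. So for $t\notin(t_-,t_+)$ we have $Q^+(P(t),t)=Q(P(t),t)=0$, and Theorem \ref{thm:crit} applies.
\end{proof}

This confirms the expectation in \cite{D} and settles the question raised in \cite{PR11}. We make no claim about existence of equilibrium measures for $t\geq t_+$.

\rmk For a polynomial with connected Julia set, the integral means spectrum of the basin of infinity is $P(t)/\log d+t-1$ \cite{BMS}. It is therefore always real analytic outside at most two points. Under the hypotheses mentioned above this is in \cite{PR11}.

\section{Hyperbolic times}
A \emph{branch} of order $|g|=n\geq0$ on a connected open set $D$ is a holomorphic map $g:D\to\cbar$ with $f^n\circ g=\mathrm{id}$. Two branches on $D$ of the same order which agree at one point are equal. The \emph{truncations} of $g$ are the branches $g_{[j]}:=f^{n-j}\circ g$, $0\leq j\leq n$. The \emph{weight} of $g$ is the function
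$$w_g:=e^{-S_n\psi\circ g}=e^{-S_n\phi\circ g}|Dg|^t.$$
Thus $w_{g\circ\gamma}=(w_g\circ\gamma)\,w_\gamma$, and a $(\phi,t)$-conformal measure satisfies $m(g(A))=\int_Aw_g\,dm$ for $A\subset D$.

\begin{dfn}
Let $\lambda,r>0$. A branch $g$ is \emph{$\lambda$-contracting} if $|Dg_{[j]}|\leq e^{-\lambda j}$ on its domain for $0\leq j\leq|g|$. An integer $n\geq1$ is a \emph{$(\lambda,r)$-hyperbolic time} for $x$ if some $\lambda$-contracting branch of order $n$ on $B(f^n(x),r)$ sends $f^n(x)$ to $x$.
\end{dfn}

Restrictions, truncations and compositions of $\lambda$-contracting branches are $\lambda$-contracting. A hyperbolic time remains one if $\lambda$ or $r$ is decreased.

\begin{lem}\label{lem:dist}
There are $r_*,C_*>0$ such that, for every branch $g$ on a ball $B(y,s)$ with $s\leq r_*$ and all $z,z'\in B(y,s/2)$,
$$\big|\log|Dg(z)|-\log|Dg(z')|\big|\leq C_*\sigma(z,z')/s.$$
If also $|Dg_{[j]}|\leq Ke^{-\lambda j}$ for all $j\leq|g|$, then
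$$|\log w_g(z)-\log w_g(z')|\leq C(\|\phi\|_{C^\alpha}+|t|)\,\sigma(z,z')^\alpha,$$
where $C$ does not depend on $g$, $y$, $\phi$ or $t$.
\end{lem}
\begin{proof}
Fix two cycles of period at least two. Take $r_*$ so small that each ball of radius at most $r_*$ is geodesically convex and misses one of them. The image of $g$ then misses that cycle, so $g$ omits two points a definite distance apart. The first estimate is Koebe's theorem for such univalent maps. For the second, add the bounds $\|\phi\|_{C^\alpha}(Ke^{-\lambda j}\sigma(z,z'))^\alpha$ over $j$.
\end{proof}

\begin{prop}\label{prop:count}
For every $\eps>0$ there are $\lambda,r,\kappa,C>0$ with the following property. For all $z\in\J$ and $n\geq1$, at most $Ce^{\eps n}$ points of $f^{-n}(z)$ have fewer than $\kappa n$ $(\lambda,r)$-hyperbolic times in $[1,n]$.
\end{prop}
\begin{proof}
We may assume $\eps<1$. Put $\beta:=\eps/3$ and $u:=\beta/(2d^2)$, and choose an integer $L$ with $(2d/L)\log(1/u)\leq\beta$. No critical point in $\J$ is periodic. So there is $\delta>0$, smaller than the distance from $\J$ to any critical point outside $\J$, such that
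\begin{equation}\label{eqn:slow}
f^i(B(c,\delta))\cap B(c,\delta)=\emptyset\qquad\text{for }c\in\Crit\cap\J,\ 1\leq i\leq L.
\end{equation}
Take $r_1\leq r_*$ such that, for $j\leq L$, all components of $f^{-j}$ of any ball of radius $r_1$ have diameter less than $\delta$. Normalise the area of $\cbar$ to be $1$.

Let $x\in f^{-n}(z)$ and $x_k:=f^k(x)$. For given $k\in[1,n]$ and $0\leq j\leq k$, let $W_j$ be the component of $f^{-j}(B(x_k,r_1))$ containing $x_{k-j}$. Call $k$ \emph{regular} if none of $W_1,\ldots,W_k$ contains a critical point and $\mathrm{area}(W_j)\leq e^{-\beta j}$ for $L<j\leq k$.

\emph{Few points have at most $n/L$ regular times.} Travel from time $n$ back to time $0$, stepping from $k$ to $k-j$ by the following rule.
\begin{itemize}
\item If $k$ is regular, take $j=1$. Given $x_k$, there are at most $d$ possibilities for $x_{k-1}$.
\item If one of $W_1,\ldots,W_k$ contains a critical point, take the least $j$ for which $W_j$ does. Then $W_{j-1}$ contains a critical value and is mapped univalently onto $B(x_k,r_1)$. Given $x_k$ and $j$, that critical value determines $W_{j-1}$ and hence $x_{k-j+1}$. There are at most $d(2d-2)$ possibilities for $x_{k-j}$.
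\item Otherwise take the least $j>L$ with $\mathrm{area}(W_j)>e^{-\beta j}$. Fewer than $e^{\beta j}$ components are this large, and $W_j$ contains only one point of $f^{-j}(x_k)$. Given $x_k$ and $j$, there are at most $e^{\beta j}$ possibilities for $x_{k-j}$.
\end{itemize}
In total, $x_k$ and $j$ leave at most $2d^2e^{\beta j}$ possibilities for $x_{k-j}$.

Suppose $x$ has at most $n/L$ regular times. There are then at most $n/L$ steps of the first kind, and at most $n/L$ steps with $j>L$. Every other step lands within $\delta$ of $\Crit\cap\J$, and by (\ref{eqn:slow}) there are at most $(2d-2)(n/L+1)$ of those. So there are at most $M:=2dn/L+2d$ steps. Summing over the possible sequences of step lengths, the number of such $x$ is at most
$$e^{\beta n}\sum_{l\leq M}\binom nl(2d^2)^l\leq e^{\beta n}u^{-M}(1+2d^2u)^n\leq u^{-2d}e^{3\beta n}.$$

\emph{Regular times give hyperbolic times.} We use Pliss's argument. Let $k$ be regular and let $g$ be the branch on $B(x_k,r_1)$ with image $W_k$. By Lemma \ref{lem:dist}, $\mathrm{area}(W_j)$ is at least a constant times $r_1^2|Dg_{[j]}(x_k)|^2$. So for some $K\geq1$, independent of $x$ and $k$,
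$$|Dg_{[j]}(x_k)|\leq Ke^{-\beta j/2},\qquad 0\leq j\leq k.$$
Let $i\in[0,k]$ maximise $e^{\beta i/4}|Dg_{[i]}(x_k)|$. The maximum is at least $1$, so $i\leq L':=(4/\beta)\log K$. Hence $W_i\supset B(x_{k-i},r_2)$, where $r_2:=r_1\|Df\|^{-L'}$.

On this ball $\gamma:=g\circ f^i$ is a branch of order $k-i$, and maximality gives $|D\gamma_{[j]}(x_{k-i})|\leq e^{-\beta j/4}$ for all $j\leq k-i$. Put $\lambda:=\beta/8$ and take $r\leq r_2/2$ with $C_*r/r_2\leq\lambda$. By Lemma \ref{lem:dist}, $\gamma$ is $\lambda$-contracting on $B(x_{k-i},r)$. So $k-i$ is zero or a $(\lambda,r)$-hyperbolic time.

A point with more than $n/L$ regular times therefore has at least $n/(L(L'+1))-1$ hyperbolic times. With $\kappa:=1/(2L(L'+1))$, this is at least $\kappa n$ once $n\geq1/\kappa$. Smaller $n$ are absorbed into $C$.
\end{proof}

\section{Returning branches}\label{sec:returns}
Fix $\eps>0$. In this section we construct an induced map which depends only on $f$ and $\eps$. We use repeatedly that, if $O$ is an open set meeting $\J$, then $f^N(O)\supset\J$ for all large $N$.

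Choose a repelling cycle, of period $q$ and exponent $\chi$, which is disjoint from the critical orbits. Along its periodic backward orbit $(p_j)$ the sequence $e^{j\chi}/|Df^j(p_j)|$ is periodic. Starting at a maximum, we obtain a point $p=p_0$ with $|Df^j(p_j)|\geq e^{j\chi}$ for all $j$.

Take $\lambda,r,\kappa$ from Proposition \ref{prop:count}, decreased so that $\lambda<\min(\eps/2,\chi)$ and $r\leq r_*$. Fix $\lambda_1\in(\lambda,\chi)$. On a small ball about $p$ the branch $\zeta$ of order $q$ fixing $p$ is $\lambda_1$-contracting, and hence so are its iterates. Inside that ball choose a ball
$$B=B(x_0,R),\qquad x_0\in\J\text{ non-periodic},\quad 2R\leq r.$$
Let $\G$ be the set of $\lambda$-contracting branches on $B$, and $\G_+$ the set of those of positive order.

\begin{lem}\label{lem:connect}
Let $O$ be an open set meeting $\J$ and let $K\geq1$. There is $a\in\G_+$ with $a(B)\subset O$ and $|Da|\leq K^{-1}e^{-\lambda|a|}$. There are two such branches with consecutive orders.
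\end{lem}
\begin{proof}
For every large $N$ there is a point of $O$ mapped to $p$ by $f^N$. It is not critical for $f^N$, so it is the image of $p$ under a local branch $b$ of order $N$. Since $\lambda_1>\lambda$, the branch $a=b\circ\zeta^k$ has the required properties for all large $k$. Use $N$ and $N+1$ with the same $k$.
\end{proof}

Since $x_0$ is not periodic, a small ball about it cannot return to itself quickly. So we can fix $\rho\leq R/8$ such that
\begin{equation}\label{eqn:strong}
g\in\G_+\text{ and }g(B(x_0,2\rho))\cap B(x_0,2\rho)\neq\emptyset\quad\Longrightarrow\quad|Dg|\leq e^{-\lambda|g|}\leq1/100.
\end{equation}
Put $V:=B(x_0,\rho)$. We shall often cancel branches as follows. Suppose $g,\gamma\in\G$, $|\gamma|\leq|g|$ and $g(z)=\gamma(z')$. Then $g':=f^{|\gamma|}\circ g\in\G$ sends $z$ to $z'$, and $g=\gamma\circ g'$ on every connected open neighbourhood of $z$ which $g'$ maps into $B$.

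\begin{lem}\label{lem:nested}
There is an open topological disc $U$ with $x_0\in U\subset B(x_0,3\rho/4)$ such that, for $g\in\G_+$, $g(V)\cap U\neq\emptyset$ implies $g(V)\subset U$.
\end{lem}
\begin{proof}
Let $A_0:=V$, and let $A_{k+1}$ be the union of $V$ and all sets $g(A_k)$, $g\in\G_+$, which meet $V$. By induction and (\ref{eqn:strong}), the $A_k$ are open, connected, increasing and contained in $B(x_0,2\rho)$. Let $V'$ be their union. If $g\in\G_+$ and $g(V')$ meets $V$, then $g(V')\subset V'$.

We claim that if $g\in\G_+$ and $g(A_i)$ meets $A_j$, then $g(V')\subset V'$. We use induction on $i+j$. The claim holds if $g(A_i)$ meets $V$, in particular if $j=0$. Otherwise $g(A_i)$ meets some $\gamma(A_{j-1})$ which meets $V$, so that $\gamma(V')\subset V'$. There are three cases.
\begin{itemize}
\item If $|g|=|\gamma|$, then $g=\gamma$.
\item If $|g|>|\gamma|$, put $g':=f^{|\gamma|}\circ g$. Then $g'(A_i)$ meets $A_{j-1}$, so $g'(V')\subset V'$ by induction. Hence $g(V')=\gamma(g'(V'))\subset V'$.
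\item If $|g|<|\gamma|$, put $\gamma':=f^{|g|}\circ\gamma$. Then $\gamma'(A_{j-1})$ meets $A_i$, so $\gamma'(V')\subset V'$ by induction. Hence $g(V')$ contains $\gamma(V')$ and meets $V$.
\end{itemize}
This proves the claim. By cancellation, any two sets $g(V')$, $g\in\G$, are nested or disjoint.

Let $U'$ be the union of $B(x_0,\rho/2)$ and all sets $g(V')$, $g\in\G_+$, which meet this ball. It is open and connected, and lies in $B(x_0,3\rho/4)$ by (\ref{eqn:strong}). By nestedness, each $g(V')$ with $g\in\G_+$ which meets $U'$ is contained in $U'$.

Let $Z$ be the component of $\cbar\setminus U'$ containing $\cbar\setminus B(x_0,3\rho/4)$. Then $U:=\cbar\setminus Z$ is an open topological disc. Suppose the connected set $g(V)$ meets $U$. Either it meets $U'$ and lies in $U'$, or it lies in a component of $\cbar\setminus U'$ other than $Z$. In both cases it lies in $U$.
\end{proof}

Call $g\in\G_+$ a \emph{return} if $g(V)\subset U$, and let $\R$ be the set of returns. By (\ref{eqn:strong}), a return has derivative at most $1/100$ and maps $B$ into $B$. So $\R$ is a semigroup and $\G\circ\R\subset\G$. Cancellation and Lemma \ref{lem:nested} give
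\begin{equation}\label{eqn:factor}
g,\gamma\in\G,\ |\gamma|<|g|,\ g(U)\cap\gamma(U)\neq\emptyset\quad\Longrightarrow\quad g\in\gamma\circ\R.
\end{equation}

A return is \emph{prime} if it is not a composition of two returns. Let $I$ be the set of primes. By (\ref{eqn:factor}) the sets $g(U)$, $g\in I$, are pairwise disjoint. Hence each return is a composition of primes in exactly one way. Let $\R_k$ be the set of compositions of $k$ primes. By Lemma \ref{lem:connect} the orders of the primes have greatest common divisor $1$. No return has order $1$, by (\ref{eqn:strong}) and $\lambda<\chi$ once $\rho$ is small enough that $f(V)\cap V=\emptyset$, which we assume. So there are at least two primes.

Call $n\geq0$ a \emph{visit} of $x$ if $x\in g(U)$ for some $g\in\G$ of order $n$. By Lemma \ref{lem:nested} and (\ref{eqn:factor}),
\begin{equation}\label{eqn:novisit}
\text{if $g\in I$ and $x\in g(U)$, then $x$ has no visit in $[1,|g|-1]$.}
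\end{equation}

The induced map is $F:=f^{|g|}$ on $g(U)$, $g\in I$. With $U_i=g(U)$ and $V_i=g(V)$, it satisfies all the requirements of Definition \ref{dfn:markov} which do not involve $m$. Since $g(\overline U)\subset U$ for every return $g$, the map
$$\pi(\omega):=\lim_{k\to\infty}\omega_1\circ\cdots\circ\omega_k(x_0)$$
is a bijection from $I^\N$ to $\Lambda:=\bigcap_k\bigcup_{g\in\R_k}g(U)\subset\J$. It conjugates the shift to $F$, and we identify the two spaces.

Finally, fix a return $a_*$ with $a_*(B)\subset U$ and $|Da_*|\leq\frac12e^{-\lambda|a_*|}$, using Lemma \ref{lem:connect}.

\section{Tails}
Let $\Omega_\eps$ be the open set of pairs with $P^+-Q^+>\eps$. Call a pair \emph{normalised} if $P^+(\phi,t)=0$. In this section $(\phi,t)\in\Omega_\eps$ is normalised, so $Q^+(\phi,t)<-\eps$. Constants may depend on the pair and on the construction above. For $g\in\G$ put $w(g):=w_g(x_0)$. By Lemma \ref{lem:dist}, $w_g$ is uniformly comparable to $w(g)$ on $V$.

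Let $S$ be either $I$ or a finite subset of some $\R_k$, and identify $S^\N$ with a subset of $\Lambda$. Put $\Phi:=-S_{|g|}\psi$ on $g(U)$, $g\in S$. Since $\|Df\|^{-|g|}\leq|Dg|\leq1$, we have $|\Phi|\leq C|g|$ there. Let $\nu_0$ be an ergodic shift-invariant probability measure on $S^\N$ with $T:=\int|\omega_1|\,d\nu_0<\infty$. Its \emph{spread}
$$\nu:=T^{-1}\sum_{g\in S}\sum_{j<|g|}f^j_*(\nu_0|_{g(U)})$$
is ergodic and $f$-invariant, with $\chi_\nu\geq\lambda$. Abramov's formula $h_\nu=h(\nu_0)/T$ holds for general inducing times \cite[Theorem 5.1]{Z}, so
\begin{equation}\label{eqn:abramov}
h_\nu-\int\psi\,d\nu=T^{-1}\Big(h(\nu_0)+\int\Phi\,d\nu_0\Big).
\end{equation}

\begin{lem}\label{lem:upper}
The sums $\sum_{g\in\R_k}w(g)$ are bounded independently of $k$.
\end{lem}
\begin{proof}
Let $S\subset\R_k$ be finite and non-empty, and put $Z:=\sum_{g\in S}w(g)$. For the Bernoulli measure $\nu_0$ with probabilities $w(g)/Z$, bounded distortion gives $h(\nu_0)+\int\Phi\,d\nu_0\geq\log Z-C$, with $C$ independent of $S$ and $k$. The left side of (\ref{eqn:abramov}) is at most $P^+=0$, so $\log Z\leq C$.
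\end{proof}

Let $H$ be the set of $y\in\J$ such that some $\lambda$-contracting branch on $B(y,R/2)$, possibly of order zero, sends $y$ into $U$. For $z\in\J$, let $\A(z)$ be the set of pairs $(x,n)$, $n\geq1$, such that:
\begin{itemize}
\item $x\in H$ and $f^n(x)=z$;
\item $n$ is a $(\lambda,R)$-hyperbolic time for $x$;
\item $x$ has no visit in $[1,n-1]$.
\end{itemize}

\begin{lem}\label{lem:pieces}
There is $A<\infty$ such that $\sum_{(x,n)\in\A(z)}e^{-S_n\psi(x)}\leq A$ for all $z\in\J$.
\end{lem}
\begin{proof}
We close each pair up to a return with boundedly many prime factors.

Cover $H$ by finitely many balls $B(y_i,R/4)$ with $y_i\in H$. The branch at $y_i$ in the definition of $H$ has image in $B$. Following it by $a_*$ gives a $\lambda$-contracting branch $b_i:B(y_i,R/2)\to U$. By Lemma \ref{lem:connect} and compactness, there is a finite subset of $\G$ which contains, for each $z\in\J$, a branch $a$ with $a(B)\subset\Delta:=B(z,\rho/8)$. Fix $z$ and such an $a$.

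Let $(x,n)\in\A(z)$, and let $g$ be the corresponding branch on $B(z,R)$. Choose $i$ with $x\in B(y_i,R/4)$. Then $g(\Delta)\subset B(y_i,R/3)$, so
$$\ell:=b_i\circ g\circ a$$
is a return. The pair $(\ell,i)$ determines $(x,n)$. The finitely many functions $w_{b_i}$ are bounded below on the balls $B(y_i,R/3)$. So Lemma \ref{lem:dist} gives $w(\ell)\geq c\,e^{-S_n\psi(x)}$, with $c>0$ independent of $z$, $x$ and $n$.

Write $\ell=\gamma_1\circ\cdots\circ\gamma_k$ with $\gamma_s\in I$, and put $\ell_s:=\gamma_s\circ\cdots\circ\gamma_k$. We claim that at most one $\ell_s$ has order strictly between $|a|$ and $|a|+n$. If not, two consecutive ones do:
$$\ell_{s+1}=g_{[j]}\circ a,\qquad\ell_s=g_{[j']}\circ a,\qquad0<j<j'<n.$$
The set $g_{[j]}(\Delta)$ contains $\ell_{s+1}(x_0)\in U$ and has diameter at most $\rho/4$, so it lies in $V$. The branches $g_{[j']}$ and $\gamma_s\circ g_{[j]}$ agree at $a(x_0)$, hence on $\Delta$. Therefore $g_{[j']}(\Delta)\subset\gamma_s(V)\subset U$.

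Now $\gamma:=f^{|b_i|}\circ\gamma_1\circ\cdots\circ\gamma_{s-1}$ belongs to $\G$ and has order $n-j'$. The branches $g$ and $\gamma\circ g_{[j']}$ agree at $a(x_0)$, hence on $\Delta$. So $x=g(z)\in\gamma(U)$, and $n-j'\in[1,n-1]$ is a visit of $x$. This contradiction proves the claim.

The orders of the $\ell_s$ are distinct and at most $|a|+n+|b_i|$, so $k\leq|a|+|b_i|+2$. This is bounded uniformly, and Lemma \ref{lem:upper} completes the proof.
\end{proof}

\begin{prop}\label{prop:tail}
There is $\theta>0$ such that $\sum_{g\in I}e^{\theta|g|}w(g)<\infty$.
\end{prop}
\begin{proof}
For $g\in I$, let $N(g)$ be the number of $(\lambda,r)$-hyperbolic times of $g(x_0)$ in $[1,|g|-1]$.

Consider first the primes of order $n$ with $N(g)<\kappa n-1$. They give distinct points $g(x_0)\in f^{-n}(x_0)$, so by Proposition \ref{prop:count} there are at most $Ce^{\eps n}$ of them. Each has a fixed point in $U$, which is a repelling periodic point of $f$. The measure on its orbit lies in $\M^+(f)$, so $w(g)\leq Ce^{nQ^+}$ by bounded distortion. These primes contribute a finite sum whenever $\theta<-Q^+-\eps$.

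For the remaining primes we show that, for every $l\geq0$,
\begin{equation}\label{eqn:moments}
\sum_{g\in I}\binom{N(g)}{l}w(g)\leq A^{l+1}.
\end{equation}
Let $g\in I$ and $x:=g(x_0)$. Choose $0=k_0<k_1<\cdots<k_l<k_{l+1}=|g|$, where $k_1,\ldots,k_l$ are $(\lambda,r)$-hyperbolic times for $x$. Put $z_i:=f^{k_i}(x)$. We check that
$$(z_i,k_{i+1}-k_i)\in\A(z_{i+1}),\qquad0\leq i\leq l.$$

Let $g^i$ be the $\lambda$-contracting branch of order $k_i$ on $B(z_i,r)$ sending $z_i$ to $x\in U$, with $g^0=\mathrm{id}$. It shows that $z_i\in H$. Truncating $g^{i+1}$, or $g$ if $i=l$, shows that $k_{i+1}-k_i$ is a $(\lambda,R)$-hyperbolic time for $z_i$. Suppose $z_i\in\gamma(U)$ for some $\gamma\in\G$ with $0<|\gamma|<k_{i+1}-k_i$. Since $2R\leq r$, we have $\gamma(B)\subset B(z_i,r)$, so $g^i\circ\gamma\in\G$. Then $k_i+|\gamma|$ is a visit of $x$, contrary to (\ref{eqn:novisit}).

These $l+1$ pairs determine $g$ and the chosen times, and the product of their weights $e^{-S_{k_{i+1}-k_i}\psi(z_i)}$ is $w(g)$. Also $z_{l+1}=x_0$. Applying Lemma \ref{lem:pieces} $l+1$ times gives (\ref{eqn:moments}).

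Multiply (\ref{eqn:moments}) by $\delta^l$, where $\delta:=1/(2A)$, and sum over $l$. This gives
$$\sum_{g\in I}(1+\delta)^{N(g)}w(g)\leq2A.$$
So the primes with $N(g)\geq\kappa|g|-1$ contribute a finite sum whenever $\theta\leq\kappa\log(1+\delta)$.
\end{proof}

\section{Pressure}
We must show that the induced map carries the full pressure. The following lemma is a version of Katok's horseshoe construction (compare \cite{PU}). It is independent of Section \ref{sec:returns} and holds for every pair $(\phi,t)$.

\begin{lem}\label{lem:pesin}
Let $\nu\in\M^+(f)$, let $0<\eta<\chi_\nu$, and let $E$ be a finite set with $\nu(E)=0$. There are $z\in\J\setminus E$ and $K\geq1$ with the following property. For every small $s>0$ and infinitely many $n$, there is a family $\Hn$ of at least $e^{n(h_\nu-\eta)}$ branches $g$ of order $n$, each mapping $B(z,2s)$ into itself, such that
$$|Dg_{[j]}|\leq Ke^{-j(\chi_\nu-\eta)}\ \ (0\leq j\leq n),\qquad w_g\geq e^{-n(\int\psi\,d\nu+\eta)}\ \text{ on }B(z,s).$$
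\end{lem}
\begin{proof}
Let $(Y,\hat f,\bar\nu)$ be the natural extension, with projection $\Pi$, and let $\eta'>0$ be small compared with $\eta$. We use two results of Ledrappier \cite{L}, proved in \cite[Sections 2 and 5]{D}. For almost every $y$, the branches along the backward orbit $y$ are all defined on one ball about $\Pi y$, where the branch of order $j$ has derivative $O(e^{-j(\chi_\nu-\eta')})$. For almost every $x$, $\log\nu(B(x,u))/\log u\to h_\nu/\chi_\nu$ as $u\to0$.

Together with Birkhoff's theorem, these give a compact set $Y_0$ of positive measure and constants $s_0>0$, $K\geq1$ such that, for $y\in Y_0$ and $x=\Pi y$:
\begin{itemize}
\item the branch of order $j$ along $y$ is defined on $B(x,s_0)$, with derivative at most $Ke^{-j(\chi_\nu-\eta')}$;
\item $\nu(B(x,u))\leq Ku^{h_\nu/\chi_\nu-\eta'}$ for $0<u\leq1$;
\item $S_n\psi(x)\leq n(\int\psi\,d\nu+\eta')+K$ for all $n$.
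\end{itemize}
Choose $z\notin E$ in the support of $\Pi_*(\bar\nu|_{Y_0})$, and let $s\leq\min(s_0/3,r_*/2)$. The set $Y_1:=Y_0\cap\Pi^{-1}B(z,s)$ has positive measure. So there is $c>0$ such that $Y_n':=Y_1\cap\hat f^{-n}Y_1$ has measure at least $c$ for infinitely many $n$.

Let $\Hn$ consist of the branches of order $n$ along the points $\hat f^ny$, $y\in Y_n'$, restricted to $B(z,2s)$. Such a branch sends a point of $B(z,s)$ to $x=\Pi y\in B(z,s)$. Its image lies in $B(x,4Kse^{-n(\chi_\nu-\eta')})$, and hence in $B(z,2s)$ for large $n$. The images cover $\Pi Y_n'$, so the second item bounds $\#\Hn$ from below by a constant times $e^{n(\chi_\nu-\eta')(h_\nu/\chi_\nu-\eta')}$. The third item and Lemma \ref{lem:dist} bound the weights. Take $\eta'$ small and $n$ large.
\end{proof}

Give $I^\N$ the metric $100^{-k}$, where $k$ is the length of the longest common initial word, so that $\pi$ is Lipschitz. Let $\mathcal B$ be the Banach algebra of bounded complex $\alpha$-H\"older functions on $I^\N$. Put
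$$\Lop u(\omega):=\sum_{g\in I}w_g(\pi\omega)\,u(g\omega),\qquad\Pind(\phi,t):=\lim_{k\to\infty}\frac1k\log\sum_{g\in\R_k}w(g).$$
By Lemma \ref{lem:dist}, the theory of summable H\"older potentials on a countable full shift applies.

\begin{Fact}[{\cite[Chapter 2]{MU}}]\label{fact:mu}
Suppose $\sum_{g\in I}w(g)<\infty$. Then $e^{\Pind}$ is a simple eigenvalue of $\Lop$ on $\mathcal B$, and the rest of the spectrum lies in a disc of smaller radius. There is a unique probability measure $m_0$ with $\Lop^*m_0=e^{\Pind}m_0$, and it is non-atomic. There is an ergodic invariant probability measure $\nu_0$ whose density with respect to $m_0$ is bounded away from zero and infinity. If $\Phi$ is $\nu_0$-integrable, then $h(\nu_0)+\int\Phi\,d\nu_0=\Pind$.
\end{Fact}

\begin{prop}\label{prop:pressure}
For every normalised pair in $\Omega_\eps$, $\Pind(\phi,t)=0$. The function $P^+$ is real analytic on $\Omega_\eps$.
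\end{prop}
\begin{proof}
Let $(\phi,t)\in\Omega_\eps$ be normalised. The function $\log w_g\circ\pi$ depends linearly on the pair, and its norm in $\mathcal B$ is at most $C|g|(\|\phi\|_{C^\alpha}+|t|)$. Also $\|w_g\circ\pi\|_{\mathcal B}\leq Cw(g)$, by Lemma \ref{lem:dist}. So on a small complex neighbourhood of $(\phi,t)$, the $g$-th term of $\Lop$ is a holomorphic operator-valued function of norm at most $Ce^{\theta|g|}w(g)$. By Proposition \ref{prop:tail}, $\Lop$ is holomorphic there. Fact \ref{fact:mu} and analytic perturbation of a simple isolated eigenvalue \cite{K} show that $\Pind$ is real analytic near $(\phi,t)$.

Lemma \ref{lem:upper} gives $\Pind(\phi,t)\leq0$. For the reverse inequality, let $\xi>0$ be small. Since $Q^+<-\eps$, there is $\nu\in\M^+(f)$ with $h_\nu-\int\psi\,d\nu>-\xi/2$ and $h_\nu>\eps$. Then $\nu$ is non-atomic and $\chi_\nu\geq h_\nu/2>\lambda$. Take $N$ with $f^N(U)\supset\J$. Apply Lemma \ref{lem:pesin} with $\eta<\min(\xi/4,\chi_\nu-\lambda)$ and $E$ the set of critical values of $f^N$.

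For small $s$ there is a branch $b$ of order $N$, defined near $\overline{B(z,2s)}$, with values in $U$. Choose $K'\geq1$ with $|Db_{[j]}|\leq K'e^{-\lambda j}$ on $B(z,2s)$ for $j\leq N$. By Lemma \ref{lem:connect} there is $a\in\G$ with $a(B)\subset B(z,s)$ and $|Da|\leq(KK')^{-1}e^{-\lambda|a|}$. The branches $b\circ g\circ a$, $g\in\Hn$, are then $\lambda$-contracting, and so they are distinct returns of order $n+N+|a|$. Their total weight is at least a constant times $e^{n(h_\nu-\int\psi\,d\nu-2\eta)}\geq e^{-n\xi}$, for infinitely many $n$. Hence
$$\sum_{\ell\in\R}e^{\xi|\ell|}w(\ell)=\infty,$$
which forces $\Pind(\phi-\xi,t)\geq0$. Letting $\xi\to0$ gives $\Pind(\phi,t)=0$.

We have shown that $\Pind(\phi+P^+(\phi,t),t)=0$ throughout $\Omega_\eps$, for one and the same induced map. The function $P^+$ is continuous. The derivative of $\xi\mapsto\Pind(\phi+\xi,t)$ is at most $-1$, since all returns have positive order. The analytic implicit function theorem completes the proof.
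\end{proof}

For a normalised pair in $\Omega_\eps$ we now regard $m_0$ and $\nu_0$ as measures on $\Lambda$. Since $\Pind=0$,
\begin{equation}\label{eqn:m0}
m_0(\ell(A))=\int_Aw_\ell\,dm_0\qquad\text{for }\ell\in\R\text{ and Borel }A\subset U.
\end{equation}
In particular $m_0(\ell(U))$ is comparable to $w(\ell)$.

\begin{prop}\label{prop:mu}
Let $(\phi,t)\in\Omega_\eps$ be normalised. The spread $\mu$ of $\nu_0$ belongs to $\M^+(f)$, satisfies $h_\mu=\int\psi\,d\mu$, and has property $4^\circ$ of Theorem \ref{thm:main}.
\end{prop}
\begin{proof}
By Proposition \ref{prop:tail} the return time has an exponential moment for $m_0$ and $\nu_0$. So $T<\infty$ and $\Phi$ is integrable. Fact \ref{fact:mu} and (\ref{eqn:abramov}) give $h_\mu=\int\psi\,d\mu$.

The tower over $(\Lambda,F,m_0)$ has full branches and a Jacobian whose logarithm is uniformly H\"older on branches. Its return times have exponential tail and greatest common divisor $1$. For such towers, \cite[Theorems 3 and 4]{Y} give exponential decay of correlations between bounded functions and functions which are H\"older with respect to the separation time. They also give the central limit theorem for the latter.

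The tower projects to $(f,\mu)$ by $(x,j)\mapsto f^j(x)$. For $x\in g(U)$ and $j<|g|$ we have $f^j(x)=g_{[|g|-j]}(F(x))$, and these truncations are $1$-Lipschitz. So H\"older functions on $\J$ lift to H\"older functions on the tower.
\end{proof}

\section{Conformal measures}
\begin{prop}\label{prop:markov}
Let $(\phi,t)\in\Omega_\eps$ be normalised and let $m$ be $(\phi,t)$-conformal. Then $m|_U=m(U)m_0$. If $m(U)>0$, in particular if $m$ is non-exceptional, then $F$ is an expanding induced Markov map for $(f,m)$ with exponential tail, and it generates $\mu$.
\end{prop}
\begin{proof}
Let $D:=U\setminus\bigcup_{g\in I}g(U)$. By (\ref{eqn:factor}) the sets $\ell(D)$, $\ell\in\R$, are pairwise disjoint, and $m(\ell(D))$ is comparable to $w(\ell)m(D)$. By (\ref{eqn:m0}), $\sum_{\ell\in\R_k}w(\ell)$ is bounded away from zero, so $\sum_{\ell\in\R}w(\ell)=\infty$. Hence $m(D)=0$.

Since $U\setminus\Lambda=D\cup\bigcup_\ell\ell(D)$, the measure $m|_U$ is carried by $\Lambda$. It is fixed by $\Lop^*$, so it is a multiple of $m_0$. The rest follows from Proposition \ref{prop:tail} and the definition of $\mu$.
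\end{proof}

\begin{prop}\label{prop:conformal}
Suppose $Q(\phi,t)<P(\phi,t)=0$. Then there is exactly one $(\phi,t)$-conformal measure, and it is non-atomic and non-exceptional.
\end{prop}
\begin{proof}
The pair is normalised and lies in $\Omega_\eps$ for small $\eps$. Fix such an $\eps$, and $N$ with $f^N(U)\supset\J$.

\emph{Construction.} Let $\E:=\G\setminus(\G\circ\R)$, which contains the identity. Every element of $\G$ is $\gamma$ or $\gamma\circ\ell$ with $\gamma\in\E$ and $\ell\in\R$. By (\ref{eqn:factor}) the sets $\gamma(U)$, $\gamma\in\E$, are pairwise disjoint, and $X:=\bigcup_{\gamma\in\E}\gamma(\Lambda)$ is the set of points with infinitely many visits. Define
$$m:=\sum_{\gamma\in\E}\gamma_*(w_\gamma m_0).$$
This is a non-atomic $\sigma$-finite measure carried by $X\subset\J$, and $m|_U=m_0$. By (\ref{eqn:m0}),
\begin{equation}\label{eqn:spread}
m(g(A))=\int_Aw_g\,dm_0\qquad\text{for all }g\in\G\text{ and Borel }A\subset U.
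\end{equation}
By Lemma \ref{lem:connect}, its support is $\J$.

\emph{Conformality.} If $g\in\G$ has order $n\geq1$, then $f\circ g=g_{[n-1]}\in\G$ and $w_{f\circ g}=e^{\psi\circ g}w_g$. So (\ref{eqn:spread}) gives $m(f(A))=\int_Ae^\psi dm$ for $A\subset g(U)$. Countably many such sets $g(U)$ cover $X$. It remains to show that $m(f(\cbar\setminus X))=0$.

By ergodicity of $\nu_0$, $m$-almost every $y$ is not a critical value and has the form $\gamma(\pi\omega)$, where the word $a_*$ occurs infinitely often in $\omega$. Put $g^k:=\gamma\circ\omega_1\circ\cdots\circ\omega_k$. Then $y\in g^k(U)$, and $e^{\lambda|g^k|}\sup_B|Dg^k|\to0$ by the choice of $a_*$. Let $x\in f^{-1}(y)$ and let $b$ be the local branch of order one sending $y$ to $x$. For all large $k$, $b\circ g^k$ is defined on $B$ and belongs to $\G$. So $x\in X$, as required.

\emph{Finiteness.} Let $E$ be the set of points of $\J$ with no neighbourhood of finite measure. For open $W\subset U$ we have $m(f^N(W))\leq\int_We^{S_N\psi}dm$. So $E$ is empty if $t\geq0$, and consists of critical values of $f^N$ if $t<0$.

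Suppose $t<0$ and $E\neq\emptyset$. As $e^{-\psi}$ is bounded, $m(A)\leq Cm(f(A))$ for all Borel $A$, and so $f(E)\subset E$. Thus $E$ contains a cycle, through a point $y$ of period $k$ say. This cycle is disjoint from $U$ and from $\Crit$, and $S_k\psi(y)\geq-kQ(\phi,t)>0$. Choose a ball $W$ about $y$ so small that:
\begin{itemize}
\item $f^k$ is injective on $W$, and $S_k\psi\geq\delta$ on $W$ for some $\delta>0$;
\item the closure of $f^k(W)$ meets $E$ only at $y$;
\item the sets $f^j(W)$, $0\leq j<k$, miss the compact set $a_*(\overline U)\subset U$.
\end{itemize}
Then $W':=f^k(W)\setminus W$ has finite measure. Almost every orbit enters $a_*(U)$, so almost every point of $W$ leaves $W$ under iteration of $f^k$. The set of points which first leave at step $j$ is mapped injectively into $W'$ by $f^{kj}$, so it has measure at most $e^{-\delta j}m(W')$. Hence $m(W)<\infty$, a contradiction. So $E$ is empty, $m$ is finite by compactness, and its normalisation is conformal.

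\emph{Uniqueness.} Let $m'$ be $(\phi,t)$-conformal. By Proposition \ref{prop:markov} it agrees with $m'(U)m$ on $U$. By conformality it does so everywhere off the finite set of critical values of $f^N$. It therefore suffices to show that $m'$ has no atoms.

If $t\geq0$, this holds because $m'$ has no atoms in $U$ and $f^N(U)\supset\J$. If $t<0$, the atoms form a finite forward-invariant set of non-critical points. Were it non-empty, it would contain a cycle. Conformality would make the sum of $\psi$ over that cycle zero, contrary to $Q(\phi,t)<0$.

The unique conformal measure has support $\J$, so it is non-exceptional.
\end{proof}

\section{Necessity of the gap}
In this section $m$ is a $(\phi,t)$-conformal measure with support $\J$, and no gap is assumed.

\begin{lem}\label{lem:nonpos}
$P^+(\phi,t)\leq0$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:pesin} to $\nu\in\M^+(f)$ with $E=\emptyset$. The sets $g(B(z,s))$, $g\in\Hn$, are pairwise disjoint. So $1\geq m(B(z,s))\,e^{n(h_\nu-\int\psi\,d\nu-2\eta)}$ for infinitely many $n$. Let $n\to\infty$ and then $\eta\to0$.
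\end{proof}

\begin{prop}\label{prop:converse}
If $(f,m)$ admits an expanding induced Markov map with exponential tail, then $Q^+(\phi,t)<0$.
\end{prop}
\begin{proof}
Now let $F,U,V,U_i,n_i,\theta$ be as in Definition \ref{dfn:markov}. A \emph{cylinder of depth $k$} is a set $\gamma(U)$, where the branch $\gamma$ on $V$ is a composition of $k$ inverse branches of $F$. We call $|\gamma|$ its order. The cylinders of depth $k$ cover almost all of $U$. The weights $w_\gamma$ have uniformly bounded distortion on $U$; this is the first step in the proof of the last lemma of \cite{D}. We draw two consequences.

First, at least two of the $U_i$ have positive measure. Otherwise $m|_U$ would be a single atom, which is impossible since $\J$ is perfect. So each cylinder of depth $k+1$ misses a definite proportion of its parent. Thus there is $\delta>0$ such that cylinders of depth $k$ have measure at most $e^{-\delta k}$.

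Second, there is $A>1$ such that $\sum e^{\theta|\gamma|}m(\gamma(U))\leq A^k$, the sum being over the cylinders of depth $k$. Put $\kappa':=\theta/(2\log A)$ and $k(n):=\lceil\kappa'n\rceil$. The cylinders of depth $k(n)$ and order greater than $n$ then have total measure at most $Ae^{-\theta n/2}$.

Take $N$ with $f^N(U)\supset\J$, and let $E$ be the set of critical values of $f^N$. Let $\nu\in\M^+(f)$ satisfy $\nu(E)=0$, and apply Lemma \ref{lem:pesin}. Let $b$ be a branch of order $N$ near $z$ with values in $U$. For $g\in\Hn$ put $\Delta:=b(g(B(z,s)))\subset U$. Then
$$m(\Delta)\geq c\,e^{-n(\int\psi\,d\nu+\eta)},$$
with $c>0$ independent of $n$. As $K$ does not depend on $s$, we can choose $s$ so small that, for all $n$ and all $j\leq n$, the diameter of $f^j(\Delta)$ is less than the distance from $U$ to $\cbar\setminus V$.

Suppose a cylinder $\gamma(U)$ of order $j\leq n$ meets $\Delta$. Then $f^j(\Delta)$ meets $U$, so it lies in $V$. Since $\Delta$ is connected, $\gamma\circ f^j$ is the identity on $\Delta$, and this determines $\gamma$. So at most $n$ cylinders of depth $k(n)$ and order at most $n$ meet $\Delta$. Hence
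$$m(\Delta)\leq Ae^{-\theta n/2}+ne^{-\delta\kappa'n}.$$
Letting $n\to\infty$ and then $\eta\to0$ gives $\int\psi\,d\nu\geq\min(\theta/2,\delta\kappa')$, a bound independent of $\nu$.

The remaining measures in $\M^+(f)$ sit on the finitely many repelling cycles which meet $E$. Let $y$ be a point of such a cycle, of period $k$. Let $\gamma$ be the branch of order $k$ fixing $y$, on a small ball $W$ about $y$ with $\gamma(W)\subset W$. The sets $\gamma^j(W\setminus\gamma(W))$, $j\geq0$, partition $W\setminus\{y\}$, which has positive finite measure. By Lemma \ref{lem:dist} their measures are comparable to $e^{-jS_k\psi(y)}m(W\setminus\gamma(W))$. Therefore $S_k\psi(y)>0$. As there are only finitely many such cycles, $Q^+(\phi,t)<0$.
\end{proof}

\end{document}
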